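\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\fA}{\mathfrak A_0}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Green functions and the two-phase problem]{Square function estimates for pairs of Green functions and the two-phase problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider two disjoint open sets in $\R^n$, each with its own divergence form elliptic operator, linear or of $p$-Laplace type. We prove that the two elliptic measures can be mutually absolutely continuous only on an $(n-1)$-rectifiable set, where both are equivalent to Hausdorff measure, provided that the mean oscillation of the coefficients is square integrable over scales. Nothing is assumed about the open sets, and the condition on the coefficients is sharp. This extends the solution of Bishop's two-phase problem from harmonic measure to $p$-harmonic measure and to pairs of different operators. The proof shows that the two Green functions are almost affine. It uses neither boundary singular integrals nor a monotonicity formula.
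\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega_1$ and $\Omega_2$ be disjoint open subsets of $\R^n$, $n\ge2$, each equipped with an elliptic operator. The two-phase problem asks what can be said about a set on which the two elliptic measures are mutually absolutely continuous. We show that such a set is rectifiable, up to a null set. The two operators may be different, they may be nonlinear, and their coefficients need only satisfy a quadratic condition.

For the Laplacian in the plane this is due to Bishop, Carleson, Garnett and Jones \cite{BCGJ} and to Bishop \cite{Bi1}, who asked about higher dimensions in \cite{Bi2}. Kenig, Preiss and Toro \cite{KPT} obtained flat blow-ups and dimension $n-1$ in two-sided NTA domains. Rectifiability was proved by Azzam, Mourgoglou and Tolsa \cite{AMT} under a capacity density condition, and by the same authors with Volberg \cite{AMTV} in general. These proofs rest on the Alt--Caffarelli--Friedman monotonicity formula and on a rectifiability criterion for the Riesz transform \cite{GT}. They have been extended to one linear operator with H\"older coefficients \cite{Pu} or coefficients of Dini mean oscillation type \cite{MMP}. For coefficients of vanishing mean oscillation, flatness was proved in \cite{AzM}.

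Those two tools are not available in the required form for two different operators, or for the $p$-Laplacian. Goering and Skorobogatova \cite{GS} proved a structure theorem of Kenig--Preiss--Toro type for two linear operators, and asked how much of the harmonic theory persists in that setting. Lewis and Nystr\"om \cite{LN} proved flatness results under a two-phase condition on $p$-harmonic measures. To our knowledge, rectifiability was open both for two constant matrices when $n\geq 3$ and for the $p$-Laplacian.

Our starting point is the theorem of David, Li and Mayboroda \cite{DLM} that the Green function of a half-space is almost affine. They measure its distance to affine functions by a number that decays from one scale to the next, up to an error given by the oscillation of the coefficients, and they sum the errors. We prove a decay estimate of the same kind when the boundary is unknown. The presence of the second phase replaces the flatness of the boundary.

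\medskip
We now describe the operators. Fix $1<p<\infty$ and $\Lambda\ge1$. Let $\fA$ be the set of maps $a:\R^n\to\R^n$, of class $C^1$ away from $0$, such that $a(t\xi)=|t|^{p-2}t\,a(\xi)$ for $t\neq0$, $Da$ is $\Lambda$-Lipschitz on the unit sphere, and
\[
|Da(\xi)|\le\Lambda,\qquad Da(\xi)\zeta\cdot\zeta\ge\Lambda^{-1}|\zeta|^2\qquad\text{for }|\xi|=1,\ \zeta\in\R^n .
\]
This set is compact for the norm $\|a\|=\sup_{|\xi|=1}|a(\xi)|$. A \emph{coefficient field} is a map $\cA(y,\xi)$, measurable in $y$, with $\cA(y,\cdot)\in\fA$ for all $y$. The main examples are $A(y)\xi$, where $A$ is any real bounded elliptic matrix and $p=2$, and $|\xi|^{p-2}\xi$.

\begin{defn}\label{d:pair}
Let $\Omega_1,\Omega_2$ be disjoint open subsets of an open set $D\subset\R^n$, and let $\cA_1,\cA_2$ be coefficient fields. A \emph{two-phase pair} consists of nonnegative $u_1,u_2\in W^{1,p}_{loc}(D)$ such that $\dv\cA_i(y,\nabla u_i)=0$ in $\Omega_i$ and $u_i=0$ quasi-everywhere in $D\setminus\Omega_i$. Then $u_i$ is a subsolution in $D$, and
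\begin{equation}\label{riesz}
\int\vp\,d\mu_i=-\int\cA_i(y,\nabla u_i)\cdot\nabla\vp\,dy,\qquad \vp\in C_c^\infty(D),
\end{equation}
defines a positive measure $\mu_i$ on $D\cap\partial\Omega_i$.
\end{defn}

When $\cA_i=|\xi|^{p-2}\xi$, $\mu_i$ is the $p$-harmonic measure associated with $u_i$. When $\Omega_i$ is a bounded domain, $\cA_i=A_i^T\xi$, and $u_i$ is the Green function with pole $X_i\notin D$, $\mu_i$ is the elliptic measure of $-\dv(A_i\nabla)$ with pole $X_i$.

As in \cite{DLM}, we measure the oscillation of the coefficients in $L^2$. Set
\[
\gamma(x,r)^2=\sum_{i=1}^2\ \inf_{a\in\fA}\ r^{-n}\int_{B(x,r)\cap\Omega_i}\|\cA_i(y,\cdot)-a\|^2\,dy .
\]
Each field is compared with its own constant, so $\cA_1$ and $\cA_2$ are unrelated. Here is the main result.

\begin{theorem}\label{mt1}
Let $(u_1,u_2)$ be a two-phase pair, and let $E$ be a Borel set on which $\mu_1$ and $\mu_2$ are mutually absolutely continuous. Suppose that
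\begin{equation}\label{dini}
\int_0^1\gamma(x,r)^2\,\frac{dr}r<\infty\qquad\text{for $\mu_1$-almost every }x\in E .
\end{equation}
Then there is an $(n-1)$-rectifiable Borel set $E'\subset E$ with $\mu_i(E\setminus E')=0$, on which $\mu_1$, $\mu_2$ and $\cH^{n-1}$ are mutually absolutely continuous.
\end{theorem}

Condition \eqref{dini} is automatic for constant coefficients. It also holds if each $\cA_i$ has, in $\Omega_i$, a modulus of continuity $\theta$ with $\int_0^1\theta(r)^2\,dr/r<\infty$. Thus the theorem covers $p$-harmonic measure for every $p$, and any two linear operators with square Dini coefficients. In these cases, if $\partial\Omega_1\cap\partial\Omega_2$ is purely unrectifiable, the two measures are mutually singular. Section \ref{s:opt} shows that the square in \eqref{dini} cannot be improved.

Theorem \ref{mt1} comes from an estimate on the functions themselves. Fix $\rho=1/(40n)$ and set
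\[
\beta(x,r)=\inf\fint_{B(x,r)}\Big(\frac{|v-\ell|}r+|\nabla v-\nabla\ell|\Big)dy,\qquad v=\frac{u_1}{\lambda_1}-\frac{u_2}{\lambda_2}.
\]
The infimum is over all $\lambda_1,\lambda_2>0$ and all affine functions $\ell$ with $|\nabla\ell|=1$ and $|\ell(x)|\le\rho r/4$. This number plays the role of $\beta_u^{1/2}$ in \cite{DLM}.

\begin{theorem}\label{mt2}
Let $(u_1,u_2)$ be a two-phase pair, and let $\mu_1,\mu_2$ be mutually absolutely continuous on a Borel set $E$. The following holds at $\mu_1$-almost every $x\in E$.
\begin{enumerate}
\item If $\gamma(x,r)\to0$ as $r\to0$, then $\beta(x,r)\to0$, both $\Omega_i$ have Lebesgue density $1/2$ at $x$, and $\log\mu_i(B(x,r))/\log r\to n-1$.
\item If $\int_0^1\gamma(x,r)^2\,dr/r<\infty$, then $\int_0^{r_0}\beta(x,r)^2\,dr/r<\infty$ for small $r_0$.
\end{enumerate}
\end{theorem}

For linear operators, part (1) overlaps with \cite{KPT,AzM,GS}. Since three disjoint sets cannot all have density $1/2$ at a point, it has the following consequence, which for the Laplacian is Tsirelson's theorem on triple points \cite{Ts}; see also \cite{TV}.

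\begin{cor}
Consider three disjoint open sets, with three coefficient fields, and functions $u_1,u_2,u_3$ any two of which form a two-phase pair with $\gamma(x,r)\to0$ at every point of a Borel set $E$. If $\mu_1,\mu_2,\mu_3$ are mutually absolutely continuous on $E$, then they all vanish on $E$.
\end{cor}

Our results are qualitative. We do not prove a scale-invariant version involving uniform rectifiability, and the exponent $p$ is the same for both phases.

Let us describe the proof. After normalization, $v=u_1-u_2$ solves an equation whose right-hand side is a difference of the two measures, and whose coefficients jump across the unknown boundary. We add a constant antisymmetric matrix to each operator. This does not change the equation, and it makes the approximating affine function an exact solution of the frozen equation, \emph{wherever the boundary lies}. We can then linearize. The right-hand side is controlled by the martingale differences of the density of $\mu_2$ with respect to $\mu_1+\mu_2$, and these are square summable. Finally, $\beta$ controls the distance from $\mu_1$ to flat measures, and a criterion of Azzam, Tolsa and Toro \cite{ATT} applies.

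Several ingredients are borrowed. The scheme of freezing coefficients and iterating is that of \cite{DLM}, and the passage from the Green function to its measure through \eqref{riesz} is as in \cite{BTZ}. Adding antisymmetric matrices is a standard device. Martingale differences were compared with transport distances by Orponen \cite{Or}. The use of touching balls goes back to Caffarelli \cite{CS}, and the limiting two-operator equation was studied, in the linear case, in \cite{AnM,CDS}.

Section \ref{s:prel} collects facts about solutions. Section \ref{s:decay} proves the decay estimate, assuming that $\beta$ is small. Section \ref{s:flat} shows that $\beta$ is small at some scales, and Section \ref{s:sq} sums the errors. Section \ref{s:opt} contains the example.

\section{Preliminaries and properties of subsolutions}\label{s:prel}

We write $B_r=B(0,r)$ and $T_\delta(t)=\max(-\delta,\min(t,\delta))$. Unless indicated, constants depend only on $n,p,\Lambda$. Every $a\in\fA$ satisfies
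\begin{equation}\label{struct}
\begin{gathered}
(a(\xi)-a(\zeta))\cdot(\xi-\zeta)\ge c\,(|\xi|+|\zeta|)^{p-2}|\xi-\zeta|^2,\qquad |a(\xi)|\le C|\xi|^{p-1},\\
|a(\xi)-a(e)-Da(e)(\xi-e)|\le C|\xi-e|^2\quad\text{if } |e|=1,\ |\xi-e|\le\tfrac12 .
\end{gathered}
\end{equation}

We refer to \cite{HKM} for the comparison principle, the Harnack and H\"older estimates for solutions, and the facts in this paragraph. A nonnegative subsolution $u$ in $B_R$, with measure $\mu$, satisfies
\begin{equation}\label{sub}
\sup_{B_r}u+\|\nabla u\|_{L^p(B_r)}+\mu(B_r)^{1/(p-1)}\le C_{r,R}\,\|u\|_{L^1(B_R)},\qquad r<R .
\end{equation}
We always use its upper semicontinuous representative, which is quasicontinuous. The measure $\mu$ does not charge sets of zero $p$-capacity, and \eqref{riesz} extends to bounded, compactly supported, quasicontinuous $\vp\in W^{1,p}$.

For a two-phase pair, put $\sigma=\mu_1+\mu_2$ and $f=d\mu_2/d\sigma$. Our statements are local, so we may assume that $\sigma$ is finite. If $\mu_1,\mu_2$ are mutually absolutely continuous on $E$, then $0<f<1$ $\sigma$-almost everywhere on $E$. Since $\partial\Omega_1\cup\partial\Omega_2$ does not meet $\Omega_1\cup\Omega_2$,
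\begin{equation}\label{vanish}
u_1=u_2=0\qquad\sigma\text{-almost everywhere.}
\end{equation}
Also, $\nabla u_i=0$ almost everywhere outside $\Omega_i$, so we may redefine $\cA_i$ there as we please.

The first lemma prevents one phase from being much larger than the other. Set $M_i(r)=\sup_{B(x,r)}u_i$.

\begin{lem}\label{l:KM}
There is $\vartheta\in(0,1)$ with the following property. Suppose that $\overline B(x,6r)\subset D$, $u_1(x)=0$, and $\mu_1(B(x,s))\le K\mu_2(B(x,s))$ for $0<s\le2r$. Then
\[
M_1(r)\le\vartheta M_1(3r)+CK^{1/(p-1)}M_2(6r).
\]
\end{lem}

\begin{proof}
Assume first that $p\le n$, and set $W^\mu(r)=\int_0^r(s^{p-n}\mu(B(x,s)))^{1/(p-1)}\,ds/s$. Kilpel\"ainen and Mal\'y \cite[Theorem 1.6]{KM} proved that a nonnegative $\cA$-superharmonic function $w$ in $B(x,3r)$, with measure $\mu$, satisfies
\[
C^{-1}W^\mu(r)\le w(x)\le C\inf_{B(x,r)}w+CW^\mu(2r).
\]
The upper bound for $w=M_1(3r)-u_1$ gives $M_1(r)\le(1-C^{-1})M_1(3r)+W^{\mu_1}(2r)$. The lower bound for $w=M_2(6r)-u_2$ gives $W^{\mu_2}(2r)\le CM_2(6r)$. Since $W^{\mu_1}(2r)\le K^{1/(p-1)}W^{\mu_2}(2r)$, the lemma follows.

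If $p>n$, add dummy variables and use the fields $(\cA_i(y,\xi),|\xi'|^{p-2}\xi')$, to which \cite{KM} applies. The hypothesis on balls is preserved, by Fubini's theorem.
\end{proof}

\begin{lem}\label{l:comp}
Let $u^j$ be nonnegative subsolutions for fields $\cA^j$, defined on balls that exhaust $\R^n$ and locally uniformly bounded. Suppose that $\|\cA^j(y,\cdot)-a\|\to0$ locally in measure, with $a\in\fA$. Then a subsequence converges in $W^{1,1}_{loc}$ to some $u\in W^{1,p}_{loc}$, and the measures $\mu^j$ converge weakly to $\dv a(\nabla u)$.
\end{lem}

\begin{proof}
We follow \cite{BM}. By \eqref{sub}, we may assume that $u^j\to u$ in $L^p_{loc}$ and weakly in $W^{1,p}_{loc}$, and the $\mu^j$ are locally bounded. Let $\phi\geq0$ be a cutoff function. Testing with $\phi T_\delta(u^j-u)$ gives
\[
\int\phi\,\cA^j(y,\nabla u^j)\cdot\nabla T_\delta(u^j-u)\le C_\phi\delta .
\]
The same integral with $\cA^j(y,\nabla u)$ in place of $\cA^j(y,\nabla u^j)$ tends to $0$, because $\cA^j(y,\nabla u)$ converges strongly in $L^{p'}_{loc}$. Subtract and use \eqref{struct}. Since $|\{|u^j-u|\ge\delta\}|\to0$ locally and $\delta$ is arbitrary, $\nabla u^j\to\nabla u$ locally in measure. By the $L^p$ bound, $\nabla u^j$ and $\cA^j(y,\nabla u^j)$ then converge in $L^1_{loc}$.
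\end{proof}

Our linearized equation will be a flat transmission problem.

\begin{lem}\label{l:trans}
Let $\Pi$ be a hyperplane, let $M$ be an elliptic matrix that is constant on each side of $\Pi$, and let $1<s<\infty$. The constants below depend also on $s$ and the ellipticity of $M$.
\begin{enumerate}
\item For each vector field $G\in L^s(\R^n)$ there is $z_1$ with $\dv(M\nabla z_1)=\dv G$ and $\|\nabla z_1\|_{L^s}\le C\|G\|_{L^s}$.
\item If $w\in W^{1,s}(B_{2r})$ and $\dv(M\nabla w)=0$, then $w$ is continuous and smooth up to $\Pi$ from each side, and $|w|+|\nabla w|+|\nabla^2w|\le C_r\|w\|_{L^1(B_{2r})}$ in $B_r\setminus\Pi$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is a special case of the $L^s$ theory for coefficients that depend on one variable \cite{DK}, with the zero order term sent to $0$. For $w\in W^{1,2}$, part (2) is classical: one differentiates tangentially and recovers the normal derivatives from the equation. In general, mollify $w$ in the tangential variables. The result is a solution whose tangential derivatives of all orders lie in $W^{1,s}_{loc}$. By the equation, its conormal derivative is locally bounded, so it is locally Lipschitz. Apply the classical case and pass to the limit.
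\end{proof}

Finally, for a Radon measure $\mu$, let
\[
\alpha_\mu(x,r)=\frac1{r\,\mu(B(x,r))}\ \inf_{c\ge0,\,\Pi}\ \sup_\vp\Big|\int\vp\,d\mu-c\int_\Pi\vp\,d\cH^{n-1}\Big| ,
\]
where $\Pi$ is a hyperplane and $\vp$ is $1$-Lipschitz and supported in $B(x,r)$.

\begin{theorem}[\cite{ATT}]\label{t:ATT}
Let $E$ be a Borel set. Suppose that for every $x\in E$,
\[
\int_0^1\alpha_\mu(x,r)^2\,\frac{dr}r<\infty\qquad\text{and}\qquad\limsup_{r\to0}\frac{\mu(B(x,2r))}{\mu(B(x,r))}<\infty .
\]
Then $\mu|_E$ is absolutely continuous with respect to $\cH^{n-1}$ and is carried by an $(n-1)$-rectifiable set.
\end{theorem}

\section{Linearization and the conditional decay estimate}\label{s:decay}

We need a number that says how nearly proportional $\mu_1$ and $\mu_2$ are. Let $\kappa(x,r)$ be the infimum of the $\kappa>0$ for which there are $c_1,c_2>0$ such that
\begin{equation}\label{bal1}
\tfrac12\,c_2\mu_2(B(x,s))\le c_1\mu_1(B(x,s))\le2c_2\mu_2(B(x,s))\qquad\text{for }0<s\le r,
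\end{equation}
and, for all $\vp$ supported in $B(x,\rho r)$,
\begin{equation}\label{bal2}
\Big|\int\vp\,d(c_1\mu_1-c_2\mu_2)\Big|\le\kappa\,r^{1/2}[\vp]_{1/2}\,(c_1\mu_1+c_2\mu_2)(B(x,r/2)).
\end{equation}
Here $[\vp]_{1/2}$ is the H\"older seminorm of exponent $1/2$. The numbers $\beta,\gamma,\kappa$ do not change when $u_1$ and $u_2$ are multiplied by positive constants.

\begin{prop}\label{p:decay}
There are $\tau\in(0,\rho/8)$, $\eps_0>0$ and $C$ with the following property. Suppose that $B(x,r)\subset D$, $u_1(x)=u_2(x)=0$, and $(\beta+\gamma+\kappa)(x,r)<\eps_0$. Then
\begin{equation}\label{decay}
\beta(x,\tau r)\le\tfrac12\beta(x,r)+C\gamma(x,r)+C\kappa(x,r).
\end{equation}
Moreover, for $\tau r\le s\le r$,
\begin{equation}\label{inter}
\beta(x,s)+\alpha_{\mu_1}(x,s/4)\le C(\beta+\gamma)(x,r),\qquad \mu_1(B(x,s/2))\le C\mu_1(B(x,s/4)).
\end{equation}
\end{prop}

The proof takes up this section. We may assume that $x=0$ and $r=1$. Let $\beta,\gamma,\kappa$ be numbers slightly larger than the three infima, and put $\eta=\beta+\gamma+\kappa$. After dividing $u_i$ by $\lambda_i$, we have an affine function $\ell(y)=e\cdot y+b$, with $|e|=1$ and $|b|\le\rho/4$, such that
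\begin{equation}\label{small}
\int_{B_1}(|z|+g)\le C\beta,\qquad\text{where } v=u_1-u_2,\quad z=v-\ell,\quad g=|\nabla z| .
\end{equation}
Choose $a_1,a_2\in\fA$ as in the definition of $\gamma$, and redefine $\cA_i=a_i$ outside $\Omega_i$. Then $q(y)=\sum_i\|\cA_i(y,\cdot)-a_i\|$ is bounded and $\|q\|_{L^2(B_1)}\le C\gamma$. Set
\[
\ell_1=\ell^+,\qquad\ell_2=\ell^-,\qquad\Pi=\{\ell=0\},\qquad k_i=a_i(e)\cdot e\approx1 .
\]
Notice that $\dv a_i(\nabla\ell_i)=k_i\cH^{n-1}|_\Pi$. Since $u_1=v^+$ and $u_2=v^-$, we have $|u_i-\ell_i|\le|z|$. So \eqref{sub} gives $u_i\le C$ in $B_{3/4}$ and $\mu_i(B_{1/2})\le C$.

\subsection{Each phase is close to its model}
Let $N=\{|\ell|\le|z|\}$ and $H=N\cup\{g>1/2\}$. Outside $N$, the functions $v$ and $\ell$ have the same strict sign.

\begin{lem}\label{l:one}
We have $|H\cap B_{3/4}|\le C\beta$ and $\int_{H\cap B_{1/2}}|\nabla u_i|^p\le C(\beta+\gamma)$. For Lipschitz $\vp$ supported in $B_{1/2}$,
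\begin{equation}\label{flatmeas}
\Big|\int\vp\,d\mu_i-k_i\int_\Pi\vp\,d\cH^{n-1}\Big|\le C(\beta+\gamma)\|\nabla\vp\|_\infty .
\end{equation}
\end{lem}

\begin{proof}
A line parallel to $e$ that meets $B_{3/4}$ meets $B_1$ in a segment $I$ of length at least $1$. For almost every such line,
\[
|N\cap I|\le2\sup_I|z|\le2\int_I(|z|+g).
\]
With \eqref{small} and Chebyshev's inequality, this bounds $|H\cap B_{3/4}|$.

Outside $H$, either $\nabla u_i=\nabla\ell_i=0$, or $|\nabla\ell_i|=1$ and $|\nabla u_i-\nabla\ell_i|=g\le1/2$. Hence
\begin{equation}\label{offH}
|\cA_i(y,\nabla u_i)-a_i(\nabla\ell_i)|\le C(q+g)\qquad\text{outside }H .
\end{equation}
Let $\zeta\ge0$ be a cutoff function, supported in $B_{3/4}$ and equal to $1$ on $B_{1/2}$. By \eqref{vanish},
\[
\int\cA_i(y,\nabla u_i)\cdot\nabla(\zeta^pu_i)=0=\int a_i(\nabla\ell_i)\cdot\nabla(\zeta^p\ell_i).
\]
Outside $H$, the two integrands differ by at most $C(q+g+|z|)$. On $H$, the second is bounded, and the first is at least $c\zeta^p|\nabla u_i|^p-C$ by Young's inequality. This proves the second assertion. Together with \eqref{offH}, it gives
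\[
\int_{B_{1/2}}|\cA_i(y,\nabla u_i)-a_i(\nabla\ell_i)|\le C(\beta+\gamma),
\]
and \eqref{flatmeas} follows from \eqref{riesz}.
\end{proof}

\begin{lem}\label{l:match}
Let $t=(c_2k_2/c_1k_1)^{1/(p-1)}$. If $\eta$ is small, then $|t-1|\le C\eta$. Moreover, for each $\delta>0$ we have $|b|\le\delta$ as soon as $\eta$ is small enough, depending on $\delta$.
\end{lem}

\begin{proof}
Apply \eqref{bal2} and \eqref{flatmeas} to a fixed nonnegative bump function, supported in $B_\rho$ and equal to $1$ on $B_{\rho/2}$. Its integral over $\Pi$ is bounded below, because $|b|\le\rho/4$. We get $|c_1k_1-c_2k_2|\le C\eta(c_1+c_2)$, which is the first assertion. In particular $c_1\approx c_2$, so by \eqref{bal1}, Lemma \ref{l:KM} applies with $K\le C$.

Suppose that $b>\delta$; the case $b<-\delta$ is symmetric. Let $r=(1-\vartheta)b/12$. We have $u_2\le|z|$ in $B_b$ and $(u_1-b-6r)^+\le|z|$ in $B_{6r}$. Both functions are subsolutions, so \eqref{sub} gives
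\[
M_2(6r)\le C_\delta\beta,\qquad M_1(3r)\le b+6r+C_\delta\beta .
\]
Also $M_1(r)\ge\fint_{B_r}v\ge b-C_\delta\beta$. Lemma \ref{l:KM} now gives $(1-\vartheta)b/2\le C_\delta\beta$, which is false for small $\eta$.
\end{proof}

\subsection{The linearized equation}
From now on we replace $u_2$ by $tu_2$, and update $v,z,g,N,H$ accordingly. Then \eqref{small} and Lemma \ref{l:one} hold with $C\eta$ in place of $\beta$. The signed measure $\nu=\mu_1/k_1-\mu_2/k_2$ is the measure in \eqref{bal2} divided by $c_1k_1$, so
\begin{equation}\label{nu}
\Big|\int\vp\,d\nu\Big|\le C\kappa\,[\vp]_{1/2}\qquad\text{for $\vp$ supported in }B_\rho .
\end{equation}

The vector $w_i=a_i(e)/k_i-e$ is orthogonal to $e$. Define an antisymmetric matrix by $K_i\xi=(w_i\cdot\xi)e-(e\cdot\xi)w_i$. Then
\begin{equation}\label{key}
a_i(e)/k_i+K_ie=e\qquad\text{for both }i=1\text{ and }i=2 .
\end{equation}
Put $\cB(y,\xi)=\cA_i(y,\xi)/k_i+K_i\xi$, with $i=1$ where $v>0$ and $i=2$ elsewhere. The fields $\cA_i$ are odd in $\xi$, and $\dv(K_i\nabla u_i)=0$. Therefore
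\begin{equation}\label{eqZ}
\dv Z=\nu,\qquad\text{where }Z=\cB(y,\nabla v)-e .
\end{equation}
The point of \eqref{key} is that $|\cB(y,e)-e|\le Cq$ everywhere, whatever the shape of $\{v>0\}$.

Let $M$ be the elliptic matrix equal to $Da_i(e)/k_i+K_i$, with $i=1$ where $\ell>0$ and $i=2$ elsewhere. Write $B=B_{\rho/2}$.

\begin{lem}\label{l:lin}
There are $s\in(1,p)$ and $\theta>0$ such that $z=w+z_1$ in $B$, where $w\in W^{1,s}(B)$, $\dv(M\nabla w)=0$, and
\[
\|z_1\|_{W^{1,1}(B)}\le C(\gamma+\kappa+\eta^{1+\theta}).
\]
\end{lem}

\begin{proof}
\emph{Step 1: an energy estimate.} Let $m=\max(1,p-1)<p$ and $\Psi(g)=g^2(1+g)^{p-2}$. By \eqref{struct} and \eqref{key}, $|Z|\le C(q+g)$ where $g\le1/2$, and $|Z|\le Cg^m$ elsewhere. So Lemma \ref{l:one} gives
\begin{equation}\label{crude}
\int_{B_{1/2}}|Z|+\int_{B_{1/2}\cap\{g>1/2\}}g^p\le C\eta .
\end{equation}
Since $K_i$ is antisymmetric and $q$ is bounded, we also have
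\[
Z\cdot\nabla z\ge c\Psi(g)-Cqg\ge\tfrac c2\Psi(g)-Cq^2 .
\]

Let $0<\delta<1$. We test \eqref{eqZ} with $\vp=\phi T_\delta(z)$, where $\phi\ge0$ is a cutoff function supported in $B_\rho$ and equal to $1$ on $B$. When $p<2$, the terms $K_i\nabla u_i\cdot\nabla\vp$ require a comment. Because $K_i\nabla v\cdot\nabla v=0$, they depend only linearly on $\nabla v$, so they are integrable. Their integrals vanish, as one sees by smoothing $v$ and the Lipschitz functions $t^\pm$ and $T_\delta$.

By \eqref{vanish}, $z=-\ell$ $\sigma$-almost everywhere. Thus the measure $\nu$ only sees the function $\phi T_\delta(\ell)$, whose H\"older seminorm is at most $C\delta^{1/2}$. From \eqref{nu} and \eqref{crude},
\[
\int_{\{|z|<\delta\}}\phi\,Z\cdot\nabla z=\int\phi T_\delta(\ell)\,d\nu-\int T_\delta(z)\,Z\cdot\nabla\phi\le C\delta^{1/2}\kappa+C\delta\eta .
\]
Let $S=B\cap\{|z|\ge\delta\}$. The Sobolev inequality and \eqref{small} give $|S|\le C(\eta/\delta)^{n/(n-1)}$. Choosing $\delta=\eta^{1/(2n)}$ and $\theta_0=1/(4n)$, we obtain
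\begin{equation}\label{super}
|S|+\int_{B\setminus S}\Psi(g)\le C\eta^{1+\theta_0}.
\end{equation}

\emph{Step 2: the nonlinear error.} Let $F=Z-M\nabla z$. By \eqref{struct} and \eqref{key},
\[
|F|\le C(q+g^2+g\mathbf 1_N)\ \text{ where }g\le\tfrac12,\qquad |F|\le Cg^m\ \text{ where }g>\tfrac12 .
\]
Let $1<s<2$ with $ms<p$. All integrals in this step are over $B$. By \eqref{super}, and since $|N\cap B|\le C\eta$,
\[
\int_{\{g\le1/2\}}g^{2s}\le\int_{\{g\le1/2\}}g^2\le C\eta^{1+\theta_0},\qquad\int_{N\cap\{g\le1/2\}}g^s\le C\eta^{1+\theta_0/2}.
\]
On $\{g>1/2\}$ we use \eqref{super} outside $S$, and H\"older's inequality with \eqref{crude} on $S$:
\[
\int_{\{g>1/2\}}g^{ms}\le C\eta^{1+\theta_0}+C|S|^{1-ms/p}\eta^{ms/p}\le C\eta^{1+\theta_0(1-ms/p)} .
\]
At $s=1$ these three exponents of $\eta$ exceed $1$. So we can fix $s>1$ so close to $1$ that they exceed $s$ and that $s'\ge2n$. Then, for some $\theta>0$,
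\[
\|F\|_{L^s(B)}\le C(\gamma+\eta^{1+\theta}).
\]

\emph{Step 3: the decomposition.} Since $W_0^{1,s'}(B_\rho)$ embeds in $C^{1/2}$, \eqref{nu} and the Hahn--Banach theorem give $\nu=\dv G$ in $B_\rho$, with $\|G\|_{L^s}\le C\kappa$. Hence $\dv(M\nabla z)=\dv(G-F)$ in $B$. Let $z_1$ be given by Lemma \ref{l:trans}(1) for the field $(G-F)\mathbf 1_B$, normalized to have mean zero on $B$, and set $w=z-z_1$.
\end{proof}

\subsection{Proof of Proposition \ref{p:decay}}
Let $\tau<\rho/8$, to be chosen. By Lemma \ref{l:match}, we may take $\eps_0$ so small that $|b|\le\rho\tau/8$.

We have $\|w\|_{L^1(B)}\le C\eta$. Apply Lemma \ref{l:trans}(2), and expand $w$ on each side of $\Pi$ at the point $-be\in\Pi$. The value and the tangential derivatives agree from the two sides, so
\[
w=h+s_1\ell^+-s_2\ell^-+R\qquad\text{in }B_\tau .
\]
Here $h$ is affine, $\nabla h\perp e$, $|h|+|\nabla h|+|s_1|+|s_2|\le C\eta$, and $\tau^{-1}|R|+|\nabla R|\le C\tau\eta$.

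Let $P(t)=(1+s_1)t^+-(1+s_2)t^-$, so that $v=P(\ell)+h+R+z_1$. Our new competitor is
\[
v'=P^{-1}(v)=\frac{u_1}{1+s_1}-\frac{u_2}{1+s_2}.
\]
Since $|P(\ell+h)-P(\ell)-h|\le C\eta^2$ and $P^{-1}$ is $2$-Lipschitz,
\[
|v'-(\ell+h)|\le C(|R|+|z_1|+\eta^2).
\]
Next, $\nabla v=(1+s_i)e+\nabla h+\nabla R+\nabla z_1$, with $i$ determined by the sign of $\ell$, while $\nabla v'=\nabla v/(1+s_j)$, with $j$ determined by the sign of $v$. Outside $N$ we have $i=j$. Therefore
\[
|\nabla v'-\nabla(\ell+h)|\le C(|\nabla R|+|\nabla z_1|+\eta^2+\eta\mathbf 1_N).
\]
Divide $v'$ and $\ell+h$ by $|e+\nabla h|\ge1$. The resulting affine function is admissible at scale $\tau$, because $|b|+C\eta\le\rho\tau/4$ for small $\eps_0$. Using Lemma \ref{l:lin} and $|N\cap B|\le C\eta$, we get (we may assume $\theta\le1$)
\[
\beta(0,\tau)\le C_0\tau\eta+C\tau^{-n-1}(\gamma+\kappa+\eta^{1+\theta}),
\]
where $C_0$ does not depend on $\tau$. Choose $\tau$ with $C_0\tau\le1/4$, and then $\eps_0$ with $C\tau^{-n-1}\eps_0^\theta\le1/4$. This proves \eqref{decay}.

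For \eqref{inter}, return to the original competitor. It is admissible at every scale $s\in[\tau,1]$, so $\beta(0,s)\le C\beta$. For small $\eps_0$, \eqref{flatmeas} gives $\mu_1(B_{\tau/4})\ge c$, while $\mu_1(B_{1/2})\le C$. The doubling bound follows, and the bound on $\alpha_{\mu_1}$ follows from \eqref{flatmeas}. \qed

\section{Existence of flat scales}\label{s:flat}

To start the iteration we need one scale where $\beta$ is small. We first treat the exact problem with constant coefficients.

Fix $a_1,a_2\in\fA$. Call $V\in W^{1,p}_{loc}(\R^n)$ an \emph{exact solution} if $V^+$ and $V^-$ are locally bounded subsolutions for $a_1$ and $a_2$ respectively, with the same measure. Such a $V$ solves $\dv\cA(y,\nabla V)=0$, where $\cA=a_1$ on $\{V>0\}$ and $\cA=a_2$ elsewhere. So it satisfies the H\"older and Harnack estimates. By Lemma \ref{l:comp}, a locally uniform limit of exact solutions is an exact solution. Along such a sequence, the positive and negative parts converge in $W^{1,1}_{loc}$ and the measures converge weakly.

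\begin{lem}\label{l:exact}
Let $V$ be an exact solution that changes sign. Then there are $y_k\in\R^n$ and $s_k>0$ such that $V(y_k+s_k\,\cdot)/s_k$ converges locally uniformly to $\lambda_1t^+-\lambda_2t^-$, where $t=e\cdot y$, $|e|=1$, and $\lambda_1,\lambda_2>0$.
\end{lem}

\begin{proof}
Let $\mathcal V$ be the closure, for locally uniform convergence, of the set of functions $V(y+s\,\cdot)/s$. It is invariant under these rescalings, and its locally bounded subsets are precompact.

Choose a ball $B'=B(y_*,R)\subset\{V>0\}$ and a point $y_0\in\partial B'$ with $V(y_0)=0$. For large $K$, the function $\psi=e^{-K|y-y_*|^2}-e^{-KR^2}$ is a subsolution for both $a_i$ in the annulus $R/2<|y-y_*|<2R$. The comparison principle gives $V\ge c\psi$ in the inner part of the annulus and $V^-\le-C\psi$ in the outer part, where now $c,C>0$ depend on $V$. Since $V(y_0)=0$, Harnack's inequality then gives $|V(y)|\le C|y-y_0|$ near $y_0$. Let $e$ be the inner normal to $B'$ at $y_0$. Blowing up at $y_0$, we find $V_1\in\mathcal V$ with
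\begin{equation}\label{lower}
V_1(0)=0,\qquad V_1\ge ct\ \text{ for }t\geq0,\qquad V_1\ge Ct\ \text{ for }t\le0 .
\end{equation}

By the strong minimum principle, $V_1$ takes negative values. So $\lambda_2=\sup_{t<0}V_1/t$ lies in $(0,C]$. Take a sequence of points along which this supremum is approached, and move them to $-e$ by translations parallel to $\{t=0\}$ and dilations. These operations preserve the two inequalities in \eqref{lower}, and the rescaled functions are locally bounded by Harnack's inequality. We obtain $V_2\in\mathcal V$ with $V_2\ge ct$ for $t\geq0$, $V_2\ge\lambda_2t$ for $t\le0$, and $V_2(-e)=-\lambda_2$.

Consider a point of $\{t<0\}$ where $V_2=\lambda_2t$. Near that point $V_2$ is negative, so it solves $\dv a_2(\nabla V_2)=0$ and is $C^1$ by \cite{Tk}. Its gradient at the point is $\lambda_2e\neq0$. Hence, nearby, $V_2-\lambda_2t$ is a nonnegative solution of a linear uniformly elliptic equation, and so it vanishes. By connectedness, $V_2=\lambda_2t$ in $\{t\le0\}$.

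Finally, let $\lambda_1=\inf_{t>0}V_2/t\ge c$, and repeat the argument at the point $e$. The rescalings do not affect $V_2$ in $\{t\le0\}$. The limit is $\lambda_1t^+-\lambda_2t^-$, which therefore belongs to $\mathcal V$.
\end{proof}

\begin{prop}\label{p:flat}
For $\sigma$-almost every $x$ such that $0<f(x)<1$ and $\gamma(x,r)\to0$, we have $\liminf_{r\to0}\beta(x,r)=0$.
\end{prop}

\begin{proof}
Fix $\eps,r_0>0$. Let $E_0$ be the set of points $x$ as in the statement such that $\beta(x,r)\ge\eps$ for all $r<r_0$. It suffices to show that $E_0$ is null. If not, the differentiation theorems for Radon measures and \eqref{vanish} give a point $x\in E_0$ such that:
\begin{itemize}
\item $x$ is a density point of $E_0$ for the outer measure $\sigma$;
\item $x$ is a Lebesgue point of $f$ for $\sigma$, and $\liminf_{r\to0}r^{-n}\sigma(B(x,r))>0$;
\item $u_1(x)=u_2(x)=0$.
\end{itemize}
Notice that $f(x)\mu_1-(1-f(x))\mu_2=(f(x)-f)\sigma$. So, after multiplying $u_1$ and $u_2$ by constants,
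\begin{equation}\label{equal}
|\mu_1-\mu_2|(B(x,r))=o\big(\mu_1(B(x,r))\big).
\end{equation}

Let $M(r)=M_1(r)+M_2(r)$. By \eqref{sub},
\[
M(r)^{p-1}\ge cr^{p-n}\mu_1(B(x,r/2))\ge c_xr^p\qquad\text{for small } r .
\]
Hence $M(r)/r^{p'+1}\to\infty$. Fix a small $r_*$, and choose $r_j\in[1/j,r_*]$ where this ratio is at least half of its supremum on that interval. Then $r_j\to0$ and $M(Rr_j)\le2R^{p'+1}M(r_j)$ for $1\le R\le r_*/r_j$. Thus the functions $u_i^j(y)=u_i(x+r_jy)/M(r_j)$ are locally uniformly bounded.

Let $R_j\to\infty$ so slowly that $R_j^{n/2}\gamma(x,R_jr_j)\to0$, and freeze the coefficients in $B(x,R_jr_j)$. Along a subsequence, the frozen coefficients converge to some $a_1,a_2\in\fA$, and Lemma \ref{l:comp} applies. We get limits $U_1,U_2\ge0$ with $U_1U_2=0$. By \eqref{equal}, they have the same measure $\mu^\infty$. So $V=U_1-U_2$ is an exact solution, and in particular the $U_i$ are continuous.

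We claim that $V$ changes sign. Applying \eqref{sub} to $(u_i^j-\sup_{B_{R'}}U_i)^+$, with $R'>R$, we see that $\sup_{B_R}u_i^j\to\sup_{B_R}U_i$ for every $R$. Thus $V\not\equiv0$, and the inequality of Lemma \ref{l:KM} passes to the limit. Letting its radius tend to $0$, we get $U_1(0)\le CU_2(0)$, and symmetrically $U_2(0)\le CU_1(0)$. Hence $V(0)=0$, and the claim follows from the strong maximum principle.

By Lemma \ref{l:exact}, with $k$ large and fixed, there are a ball $B(y_k,2s_k)$ and an affine function $\ell(y)=e\cdot(y-y_k)$ such that $\mu^\infty(B(y_k,\rho s_k/4))>0$ and
\[
\fint_{B(y_k,2s_k)}\Big(\frac{|v-\ell|}{s_k}+|\nabla v-\nabla\ell|\Big)<2^{-n}\eps,\qquad v=\frac{U_1}{\lambda_1}-\frac{U_2}{\lambda_2}.
\]
For large $j$, the same inequality holds with $u_i^j$ in place of $U_i$. Also, the ball $B(x+r_jy_k,\rho s_kr_j/4)$ carries a fixed fraction of the $\sigma$-measure of a ball $B(x,Rr_j)$ that contains it. Since $x$ is a density point, it contains a point $x'\in E_0$. Then $\beta(x',s_kr_j)<\eps$, which contradicts the definition of $E_0$.
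\end{proof}

\section{Square function estimates}\label{s:sq}

\subsection{The numbers $\kappa$}
The next lemma does not use the equations.

\begin{lem}\label{l:kappa}
For $\sigma$-almost every $x$ with $0<f(x)<1$, we have $\kappa(x,r)\to0$ as $r\to0$, and $\sum_{k\ge0}\kappa(x,\tau^kr_0)^2<\infty$ for all small $r_0$.
\end{lem}

\begin{proof}
By the one-third trick, there are finitely many dyadic grids such that each ball $B(x,\rho r)$ lies in a cube $Q$ of one of them, with side length between $2\rho r$ and $18\rho r$. Our choice of $\rho$ gives $Q\subset B(x,r/2)$.

Fix one grid. Let $f_Q$ be the $\sigma$-average of $f$ on $Q$, and let $\Delta_k$ be the difference between the conditional expectations of $f$, with respect to $\sigma$, on the cubes of side $2^{-k-1}$ and $2^{-k}$. For $Q$ of side $2^{-j}$ with $\sigma(Q)>0$, put
\[
d(Q)=\sum_{k\ge j}2^{(j-k)/2}\fint_Q|\Delta_k|\,d\sigma .
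\]
By the Cauchy--Schwarz inequality and orthogonality,
\[
\sum_Qd(Q)^2\sigma(Q)\le C\sum_j\sum_{k\ge j}2^{(j-k)/2}\|\Delta_k\|_{L^2(\sigma)}^2\le C\|f\|_{L^2(\sigma)}^2<\infty .
\]
So for almost every $x$ we have $\sum_{Q\ni x}d(Q)^2<\infty$ in each grid. We may also assume that the averages of $f$ on cubes containing $x$, and on balls centered at $x$, tend to $f(x)$.

Given a small $r$, take $Q$ as above, of side $2^{-j}$, and set $c_1=f_Q$ and $c_2=1-f_Q$. Then \eqref{bal1} holds, and $c_2\mu_2-c_1\mu_1=(f-f_Q)\sigma$. On $Q$ we have $f-f_Q=\sum_{k\ge j}\Delta_k$, and $\Delta_k$ has mean zero on each cube of side $2^{-k}$. Therefore, for $\vp$ supported in $B(x,\rho r)$,
\[
\Big|\int\vp\,(f-f_Q)\,d\sigma\Big|\le C[\vp]_{1/2}\sum_{k\ge j}2^{-k/2}\int_Q|\Delta_k|\,d\sigma\le Cr^{1/2}[\vp]_{1/2}\,d(Q)\,\sigma(B(x,r/2)).
\]
Since $c_1$ and $c_2$ stay away from $0$, this gives $\kappa(x,r)\le C_xd(Q)$. Each cube is used for a bounded number of the radii $\tau^kr_0$, and the lemma follows.
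\end{proof}

\subsection{Proof of Theorems \ref{mt1} and \ref{mt2}}
Notice that $\gamma(x,r)\le C\gamma(x,s)$ for $r\le s\le2r$. So if $\int_0^1\gamma(x,r)^2\,dr/r<\infty$, then $\gamma(x,r)\to0$ and $\sum_k\gamma(x,\tau^kr_0)^2<\infty$ for every $r_0$.

Let $x\in E$ be a point where $\gamma(x,r)\to0$. Discarding a null set, we may assume that $u_1(x)=u_2(x)=0$ and that Proposition \ref{p:flat} and Lemma \ref{l:kappa} apply at $x$. Let $\eps_1$ be much smaller than $\eps_0$. Choose $r_0$ such that $(\gamma+\kappa)(x,r)\le\eps_1$ for all $r\le r_0$, and $\beta(x,r_0)<\eps_0/2$. Write
\[
\beta_k=\beta(x,\tau^kr_0),\qquad d_k=(\gamma+\kappa)(x,\tau^kr_0).
\]
By \eqref{decay} and induction, $\beta_k<\eps_0/2$ for all $k$, and
\begin{equation}\label{iter}
\beta_k\le2^{-k}\beta_0+C\sum_{j<k}2^{j-k}d_j .
\end{equation}

Since $d_j\to0$, we get $\beta_k\to0$, and then $\beta(x,r)\to0$ by \eqref{inter}. Apply Lemmas \ref{l:one} and \ref{l:match} at scale $r\to0$. The hyperplane $\Pi$ passes within $o(r)$ of $x$, and $N$ has vanishing relative measure in $B(x,3r/4)$. Hence each $\Omega_i$ has lower density at least $1/2$ at $x$. As they are disjoint, both have density $1/2$. Moreover, \eqref{flatmeas} gives
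\[
\frac{\mu_i(B(x,r/8))}{\mu_i(B(x,r/4))}\to2^{1-n},
\]
so $\log\mu_i(B(x,r))/\log r\to n-1$. This proves part (1) of Theorem \ref{mt2}.

If $\int_0^1\gamma(x,r)^2\,dr/r<\infty$, then $\sum d_k^2<\infty$, and \eqref{iter} gives $\sum\beta_k^2<\infty$. By \eqref{inter},
\[
\int_0^{r_0}\big(\beta(x,r)^2+\alpha_{\mu_1}(x,r/4)^2\big)\frac{dr}r<\infty,\qquad\limsup_{r\to0}\frac{\mu_1(B(x,2r))}{\mu_1(B(x,r))}<\infty .
\]
This proves part (2).

Under \eqref{dini}, the last display holds at almost every point of $E$. By Theorem \ref{t:ATT}, $\mu_1|_E$ is then carried by a rectifiable Borel subset of $E$, on which it has a density with respect to $\cH^{n-1}$. Let $E'$ be the set where this density is positive. Since $\mu_1$ and $\mu_2$ are mutually absolutely continuous on $E$, Theorem \ref{mt1} follows. \qed

\section{Optimality}\label{s:opt}

We show that \eqref{dini} cannot be replaced by a weaker size condition. The construction adapts the classical examples of singular elliptic measure \cite{CFK,MM,FJK}.

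\begin{prop}
Let $1<p<\infty$, $n\ge2$, and let $\eps_k>0$ satisfy $\eps_k/2\le\eps_{k+1}\le\eps_k$ and $\sum\eps_k^2=\infty$. There is a two-phase pair on two complementary half-spaces such that $\gamma(x,4^{-k})\le C\eps_k$ at every boundary point $x$, and $\mu_1=\mu_2$ is nonzero and singular with respect to $\cH^{n-1}$.
\end{prop}

\begin{proof}
By adding dummy variables, we may assume that $n=2$; we use coordinates $(x,t)$. We may also multiply the sequence by a constant so that $\eps_1$ is small. Let $0\le\chi\le1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $t>0$, put
\[
w(x,t)=\prod_{j\ge1}\big(1+\eps_j\chi(4^jt)\cos4^jx\big).
\]
As $t\to0$, $w(x,t)\,dx$ converges weakly to a Riesz product, which is singular because $\sum\eps_j^2=\infty$ \cite[Chapter V]{Zy}.

For $t\geq1/2$ we have $w=1$. For $t<1/2$, let $k$ be the largest integer with $4^kt<2$, and let $P(x)=\prod_{j<k}(1+\eps_j\cos4^jx)$. Then $w\approx P$,
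\[
t|\nabla\log w|\le C\sum_{j\le k}4^{j-k}\eps_j\le C\eps_k,\qquad\partial_tw=\eps_k4^k\chi'(4^kt)P(x)\cos4^kx .
\]
The frequencies of $P(x)\cos4^kx$ have modulus between $\frac234^k$ and $\frac434^k$. So its periodic primitive of mean zero is its convolution with $h(4^k\cdot)$, for a fixed Schwartz function $h$. We also have $P(x')\le C(2+4^k|x-x'|)^CP(x)$. Consequently the mean zero primitive $I$ of $\partial_tw$ in the variable $x$ satisfies $|I|\le C\eps_kw$.

The field $J=(-I,w)$ is divergence free in $\{t>0\}$. Let $u_1=t\,w^{1/(p-1)}$ there, and extend $u_1$ by $0$. Since $w\le Ct^{-C\eps_1}$ for $t\leq1$, the function $u_1$ is continuous and belongs to $W^{1,p}_{loc}(\R^2)$. Both $J$ and $J'=|\nabla u_1|^{p-2}\nabla u_1$ are of the form $w\,((0,1)+O(\eps_k))$. Hence the matrix
\[
Q=\mathrm{Id}+\frac{(J-J')\otimes J'}{|J'|^2}
\]
satisfies $QJ'=J$ and $|Q-\mathrm{Id}|\le C\eps_k$.

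Take $\cA_1(y,\xi)=Q(y)|\xi|^{p-2}\xi$. This is a coefficient field for a suitable $\Lambda$, because $\eps_1$ is small. The function $u_1$ is a solution in $\{t>0\}$, and $\mu_1$ is the Riesz product. Define $u_2$ and $\cA_2$ by reflection across $\{t=0\}$. Then $\mu_2=\mu_1$, and comparison with $|\xi|^{p-2}\xi$ gives $\gamma(x,4^{-k})\le C\eps_k$.
\end{proof}

\end{document}
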